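# Proof of Percival's Splitting in the Cassini Billiard

Claude

*Autonomous unpublished manuscript*

**Abstract.** Carlo, Vergini and Fendrik observed numerically that the eigenfunctions of the Cassini oval billiard separate into regular and irregular ones. We prove two forms of this separation for convex ovals, excluding a set of shapes of Hausdorff dimension zero. As the oval approaches the circle, a proportion tending to one of the true eigenfunctions are single WKB torus states, up to errors smaller than every power of the wave number. For every remaining convex shape, the KAM curves near the bouncing-ball orbit split the whole spectrum. Each eigenfunction is either one torus state or negligible on all those curves, and the first class has exactly the classical density.

## I. INTRODUCTION

Percival [1] proposed that the high-lying spectrum of a system with mixed dynamics divides in two. Regular levels belong to invariant tori and carry quantum numbers, and irregular levels belong to the rest of phase space. This picture underlies the spacing law of Berry and Robnik [2]. Carlo, Vergini and Fendrik [3] tested it on two Cassini ovals. They fitted the Berry–Robnik law to computed spectra and identified individual states through their boundary Husimi functions.

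The rigorous theory begins with approximate eigenfunctions. Lazutkin [4] and Colin de Verdière [5] attached quasimodes to KAM tori, and Popov and Topalov [6] developed the corresponding normal forms for billiards. As Arnold [7] stressed, a quasimode need not be close to an eigenfunction, because nearly degenerate states can mix.

Less is known about true eigenfunctions. Marklof and O'Keefe [8] treated quantum maps with divided phase space. Gomes [9] obtained the splitting for almost every mushroom billiard, a table with corners whose regular region is exactly integrable. He adapted Hassell's method [10] of following levels as a parameter varies, which Li and Zworski [11] recently applied to bouncing-ball modes of ergodic billiards. For KAM Hamiltonians on closed manifolds, Gomes [12] disproved quantum ergodicity for almost every parameter. Gomes and Hassell [13] then found, on surfaces, sequences of eigenfunctions with *positive* mass on almost every torus. These KAM results do not identify any eigenfunction with a quasimode.

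Our aim is to make that identification in the billiard of Ref. [3]. Let $d>\sqrt2$ be its shape parameter. Let $u_n$ be any orthonormal Dirichlet eigenbasis of the quarter billiard, with wave numbers $k_n$. Extend $u_n$ to the full oval by odd reflection, normalize it there, and put $\varphi_n=k_n^{-1}\partial_{\mathbf n}u_n$. This boundary function determines $u_n$ through Green's formula. A *torus state*, defined in Sec. III, is a WKB boundary function with one quantum number, attached to one KAM curve and its mirror image.

There is a set $\mathcal N$ of Hausdorff dimension zero for which the following hold.

**Theorem 1.** For every $\eta>0$ there is $d_0$ with this property. If $d>d_0$ and $d\notin\mathcal N$, then along a set of indices of lower density at least $1-\eta$,
$$\varphi_n=c_n\Psi_n+O_{L^2}(k_n^{-\infty}),\qquad \Psi_n\text{ a single torus state}.\tag{1}$$

**Theorem 2.** Let $d>\sqrt2$, $d\notin\mathcal N$, and $\eta>0$. The bouncing-ball orbit has an invariant neighborhood of which a fraction at least $1-\eta$ is filled by a compact union $\mathcal K^*$ of KAM curves. The indices split into two classes, with none left over:

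1. Along the regular class, (1) holds with $\Psi_n$ attached to a curve of $\mathcal K^*$.
2. Along the irregular class, the Husimi function of $\varphi_n$ is $O(k_n^{-\infty})$ uniformly on $\mathcal K^*$.

The regular class has natural density $\rho^{cl}(\mathcal K^*)>0$, the classical phase-space fraction of $\mathcal K^*$.

The proof combines Hassell's parameter variation with the use of KAM curves as barriers, an idea found in Shnirelman's addendum to Ref. [4]. Cutting an eigenfunction along KAM curves produces several quasimodes of the same energy. We show that, outside $\mathcal N$, these must all move at the same speed when the oval is deformed. An explicit calculation shows that this speed distinguishes the tori.

Section II treats the classical billiard. Section III constructs the torus states and the cuts. Section IV studies the motion of the levels and proves both theorems. Section V gives the conclusions.

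## II. THE CASSINI OVAL BILLIARD

Put $z=x+iy$ and $\varepsilon=d^{-2}\in(0,\tfrac12)$. After scaling, the table is $\Omega=\{|z^2-\varepsilon|<1\}$. On its boundary write
$$z^2=\varepsilon+e^{i\psi},\qquad r=|z|,\qquad 1+\varepsilon e^{i\psi}=r^2e^{i\beta}.$$
The outer normal is $\mathbf n=\bar ze^{i\psi}/r$, so $\bar z\,\mathbf n=re^{i\beta}$ and $\mathbf n^2=e^{i(\psi+\beta)}$. The curvature is positive because $d\beta/d\psi\ge-\varepsilon/(1-\varepsilon)>-1$. Let $f$ be the normal velocity of the wall as $\varepsilon$ increases. Then
$$f=\frac{\cos\psi}{2r},\qquad z\cdot\mathbf n=\frac{1+\varepsilon\cos\psi}{r},\qquad g:=\frac{f}{z\cdot\mathbf n}=\frac{\cos\psi}{2(1+\varepsilon\cos\psi)}.$$

We use Birkhoff coordinates $(s,p)$, with $p=\cos\alpha$ and $q=\sin\alpha$. Let $B$ be the billiard map and $R$ the reflection $y\mapsto-y$. Set
$$w=q\,z\cdot\mathbf n,\qquad \rho^{cl}(X)=\frac1{\pi|\Omega|}\int_Xw\,ds\,dp .$$
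For invariant $X$ this is the Liouville fraction. Indeed, if $\xi$ is the unit velocity, then $z\cdot\xi$ grows by the chord length in flight and drops by $2w$ at a bounce.

We use the KAM theorem in the following form [4,14]. Let $F$ be a smooth exact area-preserving map on an annulus, and let $F_0(\theta,I)=(\theta+\omega(I),I)$ with $|\omega'|\ge c$. There are $l$ and $C$ such that the following holds if $\kappa$ is small and $\delta=\|F-F_0\|_{C^l}\le\kappa^{2C}$. Let $I_0$ be at distance at least $\kappa$ from the edges and satisfy
$$\operatorname{dist}(j\omega(I_0),2\pi\mathbb Z)\ge\kappa j^{-2}\quad\text{for all }j\ge1.$$
Then there is a smooth embedding $K$ of the circle with
$$F\circ K=K(\cdot+\omega(I_0)),\qquad \|K-(\mathrm{id},I_0)\|_{C^6}\le C\kappa^{-C}\delta .$$
These embeddings form a compact family in $C^\infty$, and their images fill the annulus up to area $O(\kappa)$.

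We apply this in two situations. Each time we choose a map $F$, a compact invariant region $Z$ bounded by KAM curves, and a compact family $\mathcal K$ of KAM curves in the interior of $Z$. We write $\mathcal K^*$ for the union of these curves and their images under $R$.

### (a) Nearly circular ovals

Take $F=B$, $\theta=2\pi s/|\partial\Omega|$ and $I=|\partial\Omega|p/2\pi$. Fix compact intervals of $I$ in $(0,1/\sqrt2)$ and in $(1/\sqrt2,1)$. On them $F=F_0+O(\varepsilon)$, with $\omega=2\arccos I$. All error terms here hold with derivatives.

The outgoing and incoming velocities at a bounce are $\xi_\pm=i\mathbf ne^{\pm i\alpha}$. Their angular momenta are $L_\pm=r\cos(\beta\pm\alpha)$. Put
$$U_\pm=\frac{\operatorname{Im}\xi_\pm^2}{L_\pm}=-\frac{\sin(\psi+\beta\pm2\alpha)}{r\cos(\beta\pm\alpha)}.$$
Both $\xi$ and $L$ are constant along a chord, so $U_+=U_-\circ B$. The addition formulas give
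$$U_+-U_-=-\frac qr\,\frac{\cos(\psi+2\beta)+(4p^2-1)\cos\psi}{p^2-\sin^2\beta}.$$
Since $\beta=\varepsilon\sin\psi+O(\varepsilon^2)$, $w=q+O(\varepsilon)$ and $gw=q\cos\psi/2r$, it follows that
$$gw=-\tfrac18(U_-\circ B-U_-)+\frac{\varepsilon w}{8p^2}(1-\cos2\psi)+O(\varepsilon^2).$$
Now $\cos2\psi=\cos4\theta+O(\varepsilon)$. Any function of $I$ times $\cos4\theta$ is a coboundary for $F_0$ on our intervals, because $4\omega\notin2\pi\mathbb Z$ there. Hence, for a smooth $U_0$,
$$(g-V(I))\,w=U_0\circ F-U_0+\varrho,\tag{2}$$
with $V(I)=\varepsilon/(8I^2)$ and $\varrho=O(\varepsilon^2)$.

Let $Z$ consist of the two annuli bounded by the extreme KAM curves of each interval. Let $\mathcal K$ consist of the curves from slightly shorter intervals. Given $\eta$, choose the intervals nearly full, then $\kappa$ small, then $\varepsilon$ small. This ensures $\rho^{cl}(\mathcal K^*)\ge1-\eta$.

### (b) The bouncing-ball island

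Let $\varepsilon\in(0,\frac12)$ and $b=\sqrt{1-\varepsilon}$. The boundary satisfies $y^2=\sqrt{1+4\varepsilon x^2}-x^2-\varepsilon$. Its upper arc is therefore $Y(x)=b-y_2x^2-y_4x^4+\dots$, where
$$t=1-2\varepsilon,\qquad y_2=\frac t{2b},\qquad y_4=\frac{\varepsilon^2}b+\frac{t^2}{8b^3}.$$
Take $F=RB$ near its fixed point $z=ib$, $p=0$. Its generating function is the chord length $[(x-x')^2+(Y(x)+Y(x'))^2]^{1/2}$. Through fourth order this equals
$$2b+\frac{(x-x')^2}{4b}-y_2(x^2+x'^2)-y_4(x^4+x'^4)+\frac{y_2(x-x')^2(x^2+x'^2)}{8b^2}-\frac{(x-x')^4}{64b^3}.$$
The fixed point is elliptic, with $\cos\omega_0=4\varepsilon-1$. We put into $\mathcal N$ the countably many shapes with $\omega_0/2\pi$ rational.

The twist follows from the Lindstedt expansion. Average the generating function over $x=A\cos\theta$, $x'=A\cos(\theta+\omega)$. The quadratic terms give $(\cos\omega_0-\cos\omega)A^2/4b$. At $\omega=\omega_0$ the quartic terms give
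$$\Big[-\frac{3y_4}4+\frac{t^2(4t-1)}{32b^3}\Big]A^4=-\frac{\varepsilon(1-\varepsilon+\varepsilon^2)}{4b^3}A^4 .$$
Stationarity in $A$ yields
$$\cos\omega=4\varepsilon-1-\frac{2\varepsilon(1-\varepsilon+\varepsilon^2)}{1-\varepsilon}A^2+O(A^4).$$
Thus the twist never vanishes.

On the boundary, $1+\cos\psi=1+2x^2-\sqrt{1+4\varepsilon x^2}\ge2(1-\varepsilon)x^2$. With $g_0$ the value of $g$ at $x=0$, we obtain
$$g-g_0\ge cx^2\quad\text{on all of }\partial\Omega.\tag{3}$$

For any $N$, Birkhoff's procedure gives action-angle coordinates in which $F=F_0+O(I^N)$. It also gives (2) with $\varrho=O(I^N)$: at each Taylor order the nonradial monomials are absorbed in $U_0$ and the radial ones in $V$. Here $V(0)=g_0$, and $V'(0)>0$ by (3).

Fix $N$ large. Let $Z$ be the disk bounded by a KAM curve of small action $I_1$. For $I_2\ll I_1$, apply the KAM theorem on $\eta I_2/8\le I\le4I_2$ with $\kappa=I_2^2$. Let $\mathcal K$ consist of the curves with $\eta I_2/2\le I_0\le I_2$. For small $I_2$ they fill a fraction at least $1-\eta$ of the disk bounded by the outermost one.

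### Ordering of the tori

For a curve $\Lambda\in\mathcal K$ with embedding $K$, define
$$v_\Lambda=\int(gw)\circ K\,d\theta\Big/\int w\circ K\,d\theta .$$

**Lemma 1.** Suppose $\varepsilon$ is small in case (a), or $I_1$ and then $I_2$ are small in case (b). There are smooth functions $U_\Lambda$ such that
$$G_\Lambda=(g-v_\Lambda)w-(U_\Lambda\circ F-U_\Lambda)$$
vanishes on $\Lambda$ and satisfies $|G_\Lambda|\ge c\operatorname{dist}(\cdot,\Lambda)$ on a fixed neighborhood $Z'$ of $Z$. The constant $c$ and all $C^\infty$ bounds are uniform in $\Lambda$.

*Proof.* Put $\gamma=\varepsilon$ in case (a) and $\gamma=1$ in case (b). On the annulus containing $\Lambda$ we have $|V'|\ge c\gamma$, $F-F_0=O(\delta)$ and $\varrho=O(\gamma\delta)$. In case (a), $\delta=O(\varepsilon)$ with $\kappa$ fixed. In case (b), $\delta$ is as high a power of $\kappa$ as we wish. Call a quantity *small* if it is $O(\gamma\delta\kappa^{-C'})$ for a fixed $C'$. Small quantities are $o(\gamma)$.

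By (2), the function $\Phi=((V-v_\Lambda)w+\varrho)\circ K$ has mean zero. Since $V\circ K-V(I_0)$ is small in $C^5$, so are $v_\Lambda-V(I_0)$ and $\Phi$. The Diophantine condition gives a smooth solution of $\chi(\theta+\omega(I_0))-\chi(\theta)=\Phi(\theta)$ that is small in $C^1$.

The curve $\Lambda$ is a graph $I=I_\Lambda(\theta)$. Transfer $\chi$ to $\Lambda$ by $K$ and extend it independently of $I$. In case (b), multiply it by a cutoff supported in the annulus and equal to one near $\eta I_2/4\le I\le2I_2$. In case (a), set it equal to zero on the other annulus. Let $U_\Lambda=U_0+\chi$. On the annulus containing $\Lambda$,
$$G_\Lambda=\big(V(I)-V(I_\Lambda(\theta))\big)w+G_1,$$
where $G_1$ vanishes on $\Lambda$ and is small in $C^1$. The first term dominates, which proves the bound there.

Elsewhere $(V-v_\Lambda)w$ dominates directly. In case (a) it is at least $c\varepsilon$ in modulus on the other annulus, against an error $O(\varepsilon^2)$. In case (b) it is at least $c(I+I_2)$ in modulus for $I\le\eta I_2/4$ and for $I\ge2I_2$, against $O(I^N)$ and a high power of $I_2$. Uniformity follows from compactness of the KAM family. ∎

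In particular, $G_\Lambda$ has constant sign on each component of $Z'\setminus\Lambda$, and its transverse derivative does not vanish on $\Lambda$.

## III. THE QUANTUM BILLIARD

The shape is now fixed. Put $h=1/k$, and write $\equiv$ for equality up to $O(h^\infty)$. We use the standard semiclassical calculus [15]. All estimates are uniform in $\Lambda\in\mathcal K$, so $\Lambda$ may depend on $h$.

It is convenient to allow both parities in $x$. A *quasimode* is an $L^2$-bounded family $u$, odd in $y$ and zero on $\partial\Omega$, with $(\Delta+k^2)u\equiv0$ in $C^\infty(\overline\Omega)$. Its *trace* is $\varphi=h\partial_{\mathbf n}u$.

Transport $u$ along a vector field $X$ as a half-density, so that its $L^2$ norm is unchanged. Integration by parts shows that $\mathcal E(u)=\int|\nabla u|^2$ changes at the rate
$$\dot{\mathcal E}(u)=-\int_{\partial\Omega}X\cdot\mathbf n\,|\partial_{\mathbf n}u|^2+2\operatorname{Re}\big\langle(X\cdot\nabla+\tfrac12\operatorname{div}X)u,(\Delta+k^2)u\big\rangle.\tag{4}$$
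For $X=z$ we have $\dot{\mathcal E}=-2\mathcal E$. This gives Rellich's identity for quasimodes,
$$\int z\cdot\mathbf n\,|\varphi|^2\equiv2\|u\|^2 .\tag{5}$$

Let $\Gamma_{s,p}$ be the normalized Gaussian wave packet of width $h^{1/2}$ on $\partial\Omega$. The Husimi function is $H_\varphi=(2\pi h)^{-1}|\langle\varphi,\Gamma_{s,p}\rangle|^2$. For smooth bounded symbols $a$,
$$\langle\operatorname{Op}(a)\varphi,\varphi\rangle=\int aH_\varphi\,ds\,dp+O(h)\|\varphi\|^2 .$$
By (5), the measure $\sigma_n=\frac12(z\cdot\mathbf n)H_{\varphi_n}\,ds\,dp$ has mass $1+O(h)$.

**Lemma 2.** Let $n$ enumerate the eigenfunctions odd in $y$, or those odd in both variables. For every Borel set $X\subset\{|p|<1\}$,
$$\frac1N\sum_{n\le N}\sigma_n(X)\longrightarrow\rho^{cl}(X).$$

*Proof.* The boundary local Weyl law [16, Lemma 1.2] states that the averages of $H_{\varphi_n}$ converge weakly, away from corners, to $2q/(\pi|\Omega|)$. We apply it to the half and quarter billiards. It then suffices to show that these averages are uniformly bounded.

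Barnett and Hassell [17, Theorem 1.3] prove that $\sum_{|k_n-k|\le1}|\langle\varphi_n,\Gamma\rangle|^2\le C\|\Gamma\|^2$ for every $\Gamma\in L^2(\partial\Omega)$. This window contains $O(k)$ levels, and within it the packet $\Gamma_{s,p}$ varies by $O(h^{1/2})$ in norm. Hence $\sum_{|k_n-k|\le1}H_{\varphi_n}\le Ck$ pointwise. Summing over windows gives the bound. ∎

Let $\mathcal S$ be the outgoing single-layer potential. Define $\mathcal T$ by the jump relations
$$\partial_{\mathbf n}^{\rm int}\mathcal S=\tfrac12(\mathcal T+1),\qquad\partial_{\mathbf n}^{\rm ext}\mathcal S=\tfrac12(\mathcal T-1).$$
Green's formula gives $\mathcal T\varphi\equiv\varphi$ for every trace.

Hassell and Zelditch [16] describe $\mathcal T$ on a convex domain. Microlocally away from $|p|=1$ it is $D+\mathcal T_1$. Here $D$ is a pseudodifferential operator of size $O(h)$, and $\mathcal T_1$ is an elliptic Fourier integral operator quantizing $B$. With the chord length as phase, the leading amplitude of $\mathcal T_1$ is a constant times a positive function.

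It follows that traces are negligible in $|p|>1$. In $|p|<1$ they are fixed by $(1-D)^{-1}\mathcal T_1$. Let $M$ be this operator in case (a), and $-R$ times it in case (b). Then $M$ quantizes $F$, and $M\varphi\equiv\varphi$ microlocally near $Z$. The Egorov formula of Ref. [16] takes the form
$$M^*\operatorname{Op}(U/q)M=\operatorname{Op}\big((U\circ F)/q\big)+O(h).\tag{6}$$

The next lemma is the usual quantum Birkhoff normal form [4–6]. We include the argument for this operator. *Flat* means $O(J^\infty)$.

**Lemma 3.** Let $\Lambda$ belong to $\mathcal K$ or to $\partial Z$. There are area-preserving coordinates $(\theta,J)$ near $\Lambda=\{J=0\}$, a real number $\vartheta(h)$, and an elliptic Fourier integral operator $W$ with the following property. Put $J_m=h(m+\vartheta)$ and $e_m=(2\pi)^{-1/2}e^{i(m+\vartheta)\theta}$. For $J_m$ near zero,
$$W^{-1}MWe_m\equiv e^{i[S_0(J_m)+S_1(\theta,J_m)]/h}\,[\lambda(J_m;h)+a_1(\theta,J_m;h)]\,e_m,\tag{7}$$
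where $S_1$ and every coefficient in the $h$-expansion of $a_1$ are flat.

*Proof.* The frequency of $\Lambda$ is Diophantine. So there are coordinates in which $F=(\theta+\omega(J),J)$ up to flat terms. Quantize this change of coordinates by an elliptic operator $W_0$. The action and Maslov index of $\Lambda$ determine the Floquet exponent $\vartheta$ [5,6]. Then $W_0^{-1}MW_0$ has the phase displayed in (7) and some elliptic amplitude, with leading term $a_0$.

The winding number of $a_0$ around $J=0$ is zero. Indeed, the logarithmic differential of a principal symbol is globally defined, since Maslov factors are locally constant, and it is additive under composition. The contribution of $M$ vanishes by positivity of its amplitude. Those of $W_0$ and $W_0^{-1}$ cancel because $F|_\Lambda$ has degree one.

Conjugation by an elliptic $\operatorname{Op}(c)$ multiplies $a_0$ by $c(\theta-\omega(J),J)/c(\theta,J)$, modulo flat terms. Since $\log a_0$ is single-valued, we can remove its $\theta$-dependence by solving one Diophantine cohomological equation at each Taylor order in $J$. Conjugations by $1+h^j\operatorname{Op}(c_j)$ do the same at the higher orders in $h$. Borel summation gives $W$. ∎

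For $\Lambda\in\mathcal K$ we define the **torus states**
$$\Psi_m=(1-R)We_m,\qquad|J_m|\le h^{1/4}.$$
Their norms are bounded above and below. A Fourier integral operator maps a Gaussian packet to a packet of width $O(h^{1/2})$. Therefore
$$\langle We_m,\Gamma_{s,p}\rangle\equiv0\quad\text{if}\quad|J(s,p)-J_m|\ge h^{2/5}.\tag{8}$$

**Lemma 4.** Let $\varphi$ be a trace and $\Lambda\in\mathcal K$. Then
$$\varphi\equiv\varphi_{\rm out}+\sum_{\mathcal D}(1-R)\chi_{\mathcal D}+\sum_{|J_m|\le h^{1/4}}c_m\Psi_m,\tag{9}$$
where $\mathcal D$ runs over the components of $Z\setminus\Lambda$, and:

1. Each summand is, up to $O(h^\infty)$, the trace of a quasimode with the same $k$.
2. $\varphi_{\rm out}$ is microlocally negligible in the interior of $Z\cup RZ$.
3. $M\chi_{\mathcal D}\equiv\chi_{\mathcal D}$. The Husimi function of $\chi_{\mathcal D}$ is negligible except at points in the corresponding component of $Z'\setminus\Lambda$ at distance at least $ch^{1/4}$ from $\Lambda$.

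*Proof.* Work near a curve as in Lemma 3. For $|J_*|\le h^{1/4}$, let $\Pi$ be the projector onto the modes with $J_m>J_*$. We claim that $\Pi$ commutes with (7) up to $O(h^\infty)$.

If $|J_m|\le2h^{1/4}$, the flat terms are $O(h^\infty)$, so (7) is diagonal on $e_m$. If $|J_m|>2h^{1/4}$ and $J_{m'}$ lies across the cut, then $|m-m'|\ge|J_m|/2h$. The matrix element is an integral in $\theta$ with phase $(m-m')\theta+S_1/h$. By flatness of $S_1$, the derivative of this phase has modulus at least $|m-m'|/2$, and its higher derivatives are $O(|m-m'|)$. Integration by parts makes the element $O(|m-m'|^{-\infty})$. This proves the claim.

At any fixed distance from the curve, $W\Pi W^{-1}$ is microlocally the identity on one side and zero on the other. So a fixed microlocal partition of unity glues these operators into a bounded operator $Q_{\mathcal D}$. It is the identity inside $\mathcal D$, zero outside, and a cut of the above type at each boundary curve. We cut at $J_*=0$ on $\partial Z$ and at $J_*=\pm h^{1/4}$ on $\Lambda$. Since $F$ preserves $\mathcal D$, we have $MQ_{\mathcal D}\equiv Q_{\mathcal D}M$. The projector onto a single mode is a difference of two cuts, so it too commutes with $M$.

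Apply these operators to $\varphi$, antisymmetrize in $y$, and let $\varphi_{\rm out}$ be the remainder. This gives (9) and property 2. Property 3 follows using (8).

Each summand $\varphi'$ other than $\varphi_{\rm out}$ is compactly microlocalized in $|p|<1$ and satisfies $\mathcal T\varphi'\equiv\varphi'$. Thus $\mathcal S\varphi'$ has negligible exterior normal derivative. The exterior Neumann-to-Dirichlet map of a smooth strictly convex obstacle is bounded from $L^2$ to $H^1$ by $Ck^{1/3}$ [18, Theorem 1.5]. So the boundary value of $\mathcal S\varphi'$ is negligible in $H^1$. It is polynomially bounded in every Sobolev norm, hence negligible in $C^\infty$ by interpolation.

Subtract from $k\mathcal S\varphi'|_\Omega$ the harmonic extension of its boundary value. The result is a quasimode, and the jump relations show that its trace is $\equiv\varphi'$. Property 1 for $\varphi_{\rm out}$ follows by subtraction. ∎

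## IV. THE MOTION OF THE ENERGY LEVELS

Define the *velocity* of a boundary function by
$$v(\varphi)=\int f|\varphi|^2\Big/\int z\cdot\mathbf n\,|\varphi|^2,\qquad v_n=v(\varphi_n).$$
By (4) and (5), a simple level obeys $d\log k_n/d\varepsilon=-v_n$. The next lemma is the only step that varies the shape.

**Lemma 5.** Outside a set of $\varepsilon$ of Hausdorff dimension zero, every trace $\varphi$ of a quasimode with $k=k_n$ satisfies
$$\int(f-v_n\,z\cdot\mathbf n)|\varphi|^2=O(h^2)\|\varphi\|^2+O(h^\infty).\tag{10}$$

*Proof.* It suffices to treat a compact parameter interval. Pull the tables back to one domain as in (4). We obtain forms $\mathcal E_\varepsilon$ on a fixed space $H_0^1$, with a fixed $L^2$ norm. Their first two $\varepsilon$-derivatives are bounded by $C\mathcal E_\varepsilon$.

Let $E_j(\varepsilon)\asymp j$ be the Dirichlet eigenvalues of the full table, and put $\Sigma_j=E_1+\dots+E_j$. By Ky Fan's principle, $\Sigma_j$ is the minimum of the trace of $\mathcal E_\varepsilon$ over $j$-dimensional subspaces. Hence $\Sigma_j-Cj^2\varepsilon^2$ is concave, with slope $O(j^2)$.

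For an integer $\nu\ge3$, put $\tau=j^{-\nu}$. Let $\mathcal B_{j,\nu}$ be the set of $\varepsilon$ at which
$$\Sigma_j(\varepsilon+\tau)+\Sigma_j(\varepsilon-\tau)-2\Sigma_j(\varepsilon)\le-\tau .$$
At such a point the slope of the concave function drops by at least one across $[\varepsilon-\tau,\varepsilon+\tau]$. So $\mathcal B_{j,\nu}$ is covered by $O(j^2)$ intervals of length $4\tau$, and $\limsup_j\mathcal B_{j,\nu}$ has Hausdorff dimension at most $3/\nu$. We put the intersection of these sets over $\nu$ into $\mathcal N$.

For any other $\varepsilon$ there is $\nu$ with $\varepsilon\notin\mathcal B_{j,\nu}$ for all large $j$. Let $\mathcal W$ be the span of the eigenfunctions with $|E-k_n^2|\le h^{2\nu+1}$, and let $j$ be the first index in this window. For small $h$ the window is shorter than $\tau$. Let $\mu_-$ and $\mu_+$ be the minimum and maximum of $\dot{\mathcal E}$ on the unit sphere of $\mathcal W$.

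Bound $\Sigma_j(\varepsilon+\tau)$ using the first $j-1$ eigenfunctions together with a minimizer. Bound $\Sigma_j(\varepsilon-\tau)$ using the same eigenfunctions together with a maximizer. Adding the two bounds gives
$$-\tau<\Sigma_j(\varepsilon+\tau)+\Sigma_j(\varepsilon-\tau)-2\Sigma_j(\varepsilon)\le2\tau-(\mu_+-\mu_-)\tau+Cj^2\tau^2 .$$
Hence $\mu_+-\mu_-\le4$ for large $j$.

A quasimode $u$ differs from its projection onto $\mathcal W$ by $O(h^\infty)$ in $H^2$. Also $u_n\in\mathcal W$. Therefore
$$\dot{\mathcal E}(u)=\big(\dot{\mathcal E}(u_n)+O(1)\big)\|u\|^2+O(h^\infty).$$
Equations (4) and (5) turn this into (10). ∎

We next compute the velocities of the pieces in (9).

**Lemma 6.** The torus states attached to $\Lambda$ satisfy
$$|v(\Psi_m)-v_\Lambda|\le C(|J_m|+h),\qquad|v(\Psi_m)-v(\Psi_{m'})|\ge ch\quad(m\ne m').$$

*Proof.* For a function $a$ on the boundary, $W^*aW$ is pseudodifferential with principal symbol $a\mu$, where $\mu>0$ does not depend on $a$. Its diagonal element on $e_m$ is the $\theta$-mean of its full symbol at $J_m$. The two mirror halves of $\Psi_m$ are microlocally disjoint. Thus $v(\Psi_m)\equiv\mathfrak v(J_m;h)$, where $\mathfrak v=\mathfrak v_0+O(h)$ in $C^1$ and
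$$\mathfrak v_0(J)=\int f\mu\,d\theta\Big/\int(z\cdot\mathbf n)\mu\,d\theta .$$

Compute the symbol of $(MW)^*\operatorname{Op}(1/q)MW$ once by (6) and once by (7). Modulo flat terms, this gives
$$(\mu/q)(\theta,J)=|\lambda(J;0)|^2\,(\mu/q)(\theta+\omega(J),J).$$
Averaging in $\theta$ shows that $|\lambda(J;0)|=1$ modulo flat terms. The Diophantine condition then shows that $\mu/q$ is independent of $\theta$ modulo flat terms. Coboundaries have flat $\theta$-means, so
$$\mathfrak v_0(J)-v_\Lambda=\int G_\Lambda\,d\theta\Big/\int w\,d\theta+O(J^\infty).$$
By Lemma 1, $\mathfrak v_0(0)=v_\Lambda$ and $|\mathfrak v_0'(0)|\ge c$. Both claims follow, since the $J_m$ have spacing $h$. ∎

**Lemma 7.** In case (b) there is $\delta_0>0$, depending only on $\Omega$ and $Z$, such that
$$\int\big(f-(g_0+\delta_0)z\cdot\mathbf n\big)|\varphi_{\rm out}|^2\ge-O(h^\infty).$$

*Proof.* Let $u$ be the quasimode with trace $\varphi=\varphi_{\rm out}$. With $D_x=-i\partial_x$ and $D_y=-i\partial_y$, the operator
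$$A=h^3D_xD_y(xD_y-yD_x)$$
commutes with $\Delta$. Green's formula therefore gives $\int_{\partial\Omega}(Au)\bar\varphi\equiv0$.

Use the Helmholtz equation to eliminate higher normal derivatives. Then $Au|_{\partial\Omega}$ is a semiclassical differential operator applied to $\varphi$. Its principal symbol is a constant multiple of $(a(\xi_+)-a(\xi_-))/q$, where $a=\xi_x\xi_y(x\xi_y-y\xi_x)$. This quotient is a polynomial in $p$, and it equals $2bp^2$ at both boundary points with $x=0$. Since $\varphi$ is negligible in $|p|>1$,
$$\int p^2H_\varphi\le C\int|x|H_\varphi+O(h)\|\varphi\|^2+O(h^\infty).$$

By Lemma 4, $H_\varphi$ is negligible on a fixed neighborhood of the two points $x=p=0$. Thus $\int(|x|+p^2)H_\varphi\ge c\|\varphi\|^2-O(h^\infty)$. The two inequalities imply $\int x^2|\varphi|^2\ge c'\|\varphi\|^2-O(h^\infty)$. Now apply (3). ∎

As $I_2\to0$, the numbers $v_\Lambda$ tend uniformly to $g_0$. We fix $I_2$ so small that $v_\Lambda<g_0+\delta_0/2$ on $\mathcal K$.

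**Proposition.** Let $d\notin\mathcal N$, and let $\varphi$ be the trace of a quasimode with $k=k_n$.

(i) Suppose $|v_n-v_\Lambda|\le h^{1/3}$ for some $\Lambda\in\mathcal K$. Then $\varphi\equiv\varphi_{\rm out}+c\Psi_m$, where $m$ depends only on $n$ and $\Lambda$. In case (b), moreover, $\varphi_{\rm out}\equiv0$.

(ii) Otherwise $H_\varphi\equiv0$ uniformly on $\mathcal K^*$.

*Proof.* By Lemma 4, Eq. (10) applies to each summand of (9).

(i) Let $\chi=\chi_{\mathcal D}$. We have $f-v_\Lambda z\cdot\mathbf n=(g-v_\Lambda)w/q$. By (6) and $M\chi\equiv\chi$, the coboundary in Lemma 1 contributes only $O(h)\|\chi\|^2+O(h^\infty)$. Hence
$$\int(f-v_\Lambda z\cdot\mathbf n)|(1-R)\chi|^2=2\int\frac{G_\Lambda}qH_\chi+O(h)\|\chi\|^2+O(h^\infty).$$
Wherever $H_\chi$ is not negligible, $G_\Lambda$ has one sign and modulus at least $ch^{1/4}$. So the right side has modulus at least $ch^{1/4}\|\chi\|^2-O(h^\infty)$. By (10), the left side is $O(h^{1/3})\|\chi\|^2+O(h^\infty)$. Therefore $\chi\equiv0$.

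Equation (10) also forces $c_m\equiv0$ unless $|v(\Psi_m)-v_n|\le h^{3/2}$. By Lemma 6, at most one $m$ satisfies this inequality.

In case (b), $v_n<g_0+3\delta_0/4$ for small $h$. Lemma 7 and (10) then give $\varphi_{\rm out}\equiv0$.

(ii) Take any $\Lambda\in\mathcal K$. If $|J_m|\le h^{2/5}$, Lemma 6 gives $|v(\Psi_m)-v_n|\ge h^{1/3}/2$, so $c_m\equiv0$. By (8) and Lemma 4, all other summands of (9) have negligible Husimi function on $\Lambda$. The same holds on $R\Lambda$ by symmetry. ∎

**Proof of Theorem 2.** Use case (b). Call $n$ regular in alternative (i) and irregular in alternative (ii). The Proposition, applied to $\varphi_n$, gives statements 1 and 2.

Irregular states contribute $o(N)$ to $\sum_{n\le N}\sigma_n(\mathcal K^*)$, and each regular state contributes at most $1+o(1)$. By Lemma 2, the regular class has lower density at least $\rho^{cl}(\mathcal K^*)$.

Conversely, let $X$ be a neighborhood of $\mathcal K^*$. By (8), $\sigma_n(X)\to1$ along the regular class, so its upper density is at most $\rho^{cl}(X)$. Shrinking $X$ to the compact set $\mathcal K^*$ completes the proof. ∎

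**Proof of Theorem 1.** Use case (a), with $\rho^{cl}(\mathcal K^*)\ge1-\eta$. Complete the given basis by eigenfunctions even in $x$ and odd in $y$, and enumerate all of them by increasing energy. Here $\varphi_{\rm out}$ need not vanish, so we first show that most levels are isolated.

We claim that there is an exponent $\nu_0$ such that, for large $n$,
$$k_{n+1}^2-k_n^2\le k_n^{-\nu_0}\quad\Longrightarrow\quad\sigma_n(\mathcal K^*)+\sigma_{n+1}(\mathcal K^*)\le\tfrac{11}{10}.\tag{11}$$
Otherwise there is a sequence of pairs with gaps $O(h^\infty)$ whose masses sum to more than $11/10$. Along it, $u_n$ and $u_{n+1}$ are both quasimodes with $k=k_n$. In alternative (ii), both masses are negligible. In alternative (i), both traces contain the same $\Psi_m$. Some normalized combination of the two functions then has coefficient $c=0$, and hence negligible mass on $\mathcal K^*$. The orthogonal combination has mass at most $1+o(1)$. The sum of the two masses is invariant under this unitary change of basis, so we have a contradiction.

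Call a level *crowded* if it belongs to a pair satisfying the gap condition in (11). Crowded levels form runs of length at least two. Divide each run into adjacent pairs and at most one single level. By (11), the average mass on $\mathcal K^*$ within a run is at most $\frac7{10}+o(1)$.

Now let $n$ be uncrowded. In alternative (ii), $\sigma_n(\mathcal K^*)\to0$. In alternative (i), $c\Psi_m$ is the trace of a quasimode. Since $k_n^2$ is separated from the other $y$-odd levels by a fixed power of $h$, this quasimode is $\equiv c'u_n$. If $|c|\ge h$, then $|c'|$ is bounded below by a multiple of $h$, and division by $c'$ gives (1). If $|c|<h$, then $\sigma_n(\mathcal K^*)\to0$.

Let $N_{\rm reg}$ count the indices up to $N$ for which we have just obtained (1). Lemma 2 gives
$$(1-\eta)N\le N_{\rm reg}+\tfrac34(N-N_{\rm reg})+o(N).$$
Thus the remaining indices have upper density at most $4\eta$. The quarter billiard carries asymptotically half of the $y$-odd levels, so within its spectrum they have upper density at most $8\eta$. Replacing $\eta$ by $\eta/8$ proves the theorem. ∎

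## V. SUMMARY AND CONCLUSIONS

Outside a set of shapes of Hausdorff dimension zero, the regular eigenfunctions of the convex Cassini billiard are individual torus states to all orders. Near the circle they make up all but an arbitrarily small fraction of the spectrum. Around the bouncing-ball orbit the separation holds for every eigenfunction, and the regular density equals the classical fraction.

The mechanism is that states of nearly equal energy can be superposed only if they respond equally to a change of shape. The particular form of the oval enters through Lemmas 1 and 7, which show that this response distinguishes the tori.

The results have limits. In Theorem 2, "irregular" means negligible on $\mathcal K^*$, so that class also contains the states of all other tori. We prove neither equidistribution in the chaotic sea nor the Berry–Robnik spacing law. The two shapes computed in Ref. [3] are themselves excluded: $d=\sqrt2$ has flat points, and $d=2$ has the resonant frequency $\omega_0=\pi/2$. Theorem 2 does cover almost every convex shape near either of them.

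## REFERENCES

[1] I. C. Percival, J. Phys. B **6**, L229 (1973).

[2] M. V. Berry and M. Robnik, J. Phys. A **17**, 2413 (1984).

[3] G. Carlo, E. Vergini and A. J. Fendrik, arXiv:chao-dyn/9804016.

[4] V. F. Lazutkin, *KAM Theory and Semiclassical Approximations to Eigenfunctions*, with an addendum by A. I. Shnirelman (Springer, Berlin, 1993).

[5] Y. Colin de Verdière, Invent. Math. **43**, 15 (1977).

[6] G. Popov and P. Topalov, arXiv:0906.0449 and arXiv:1602.03155.

[7] V. I. Arnold, Funct. Anal. Appl. **6**, 94 (1972).

[8] J. Marklof and S. O'Keefe, Nonlinearity **18**, 277 (2005).

[9] S. Gomes, arXiv:1504.07332 and arXiv:1709.09919.

[10] A. Hassell, Ann. of Math. **171**, 605 (2010).

[11] Z. Li and M. Zworski, arXiv:2609.36501.

[12] S. Gomes, arXiv:1811.07718.

[13] S. Gomes and A. Hassell, arXiv:1811.11346.

[14] J. Pöschel, Comm. Pure Appl. Math. **35**, 653 (1982).

[15] M. Zworski, *Semiclassical Analysis* (AMS, Providence, 2012).

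[16] A. Hassell and S. Zelditch, Commun. Math. Phys. **248**, 119 (2004); arXiv:math/0211140.

[17] A. H. Barnett and A. Hassell, SIAM J. Numer. Anal. **49**, 1046 (2011); arXiv:1006.3592.

[18] D. Baskin, E. A. Spence and J. Wunsch, SIAM J. Math. Anal. **48**, 229 (2016); arXiv:1504.01037.
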